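# Entropy factorization and a sharp criterion for uniform-in-time propagation of chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a mean-field Gibbs measure satisfies approximate tensorization of entropy, uniformly in the number of particles, if and only if its free energy has a unique critical point and this point is a nondegenerate minimum. The interaction need not be small, convex, bounded or square integrable. We deduce that the same condition characterizes the uniform logarithmic Sobolev inequality for periodic Coulomb gases in dimensions 2, 3 and 4, for periodic sub-Coulomb Riesz gases, and for the confined Coulomb gas in $\mathbb R^3$. Smooth interactions of any size and sign may be added. In particular, the three-dimensional Coulomb gas satisfies this inequality at every temperature. On the torus we obtain uniform-in-time propagation and generation of chaos. For square-integrable interactions, the condition is also necessary for propagation of chaos at the optimal entropic rate.

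## 1. Introduction

Consider the particle system and its mean-field limit

$$dX^i_t=-\nabla V(X^i_t)dt-\frac1N\sum_{j\ne i}\nabla W(X^i_t-X^j_t)dt+\sqrt2\,dB^i_t,\tag{1}$$

$$\partial_t\rho_t=\nabla\cdot\big(\nabla\rho_t+\rho_t\nabla(V+W*\rho_t)\big).\tag{2}$$

Durmus, Eberle, Guillin and Zimmer [DEGZ] proved that (1) stays within $O(N^{-1/2})$ of (2) for all times, for non-convex $V$, when $\nabla W$ has a small Lipschitz constant. They asked what happens when $V=0$, $W$ is not convex, and one knows only that the stationary state is unique. The general problem is to find the property of the limit equation that decides whether the particle system behaves well uniformly in $N$ and $t$.

### 1.1 Previous results

**Regular interactions.** Uniform propagation of chaos and uniform log-Sobolev inequalities (LSI) are known under convexity or smallness [CGM, DEGZ, GLWZ, LL]. Uniform LSI is also known under flat convexity [W, CNZ]. Delarue and Tse [DT] obtained uniform weak error bounds on the torus under stability assumptions on (2).

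Delgadino, Gvalani, Pavliotis and Smith [DGPS] conjectured that the free energy determines whether the LSI is uniform. Building on [BB, BBD], Monmarché [M] proved the qualitative form of this conjecture for a class of energies with a unique minimizer, continuous forces and a finite-dimensional non-convex part.

**Singular interactions** $|x|^{-s}$, with $s=0$ meaning $-\log|x|$.

- Uniform-in-time convergence for periodic repulsive Riesz flows was proved in [CRS], with total error $N^{s/d}$ ($\log N$ if $s=0$).
- For purely repulsive kernels with $s<d/2$, bounds of order one on partition functions, and the resulting mean-field estimates, were proved in [DGR, WZ]. See also [DGR, Remark 2.10] on uniformity in time.
- Rosenzweig and Serfaty [RS] showed that a uniform modulated LSI implies generation of chaos, and verified it in dimension one.
- Rosenzweig [R] proved the uniform LSI at all temperatures for the planar Coulomb gas with quadratic confinement. That paper announces further work for $s<d/2$, and an all-temperature Coulomb Poincaré inequality in $\mathbb R^d$.
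- For $d\ge3$ and small coupling, Becker and Menegaki [BM] proved a uniform Poincaré inequality. Guillin, Liu, Nectoux and Wu [GLNW] proved the uniform LSI on $\mathbb T^3$, also at small coupling. They point out that their comparison with a product measure fails when $W\notin L^2$.

### 1.2 The criterion

Let $(E,\alpha)$ be a standard Borel probability space. A *kernel* is a symmetric measurable function $W:E^2\to\mathbb R$. Singular kernels are given a finite value on the diagonal. Write

$$\|W\|=\sup_x\int|W(x,y)|\alpha(dy),\qquad W\rho(x)=\int W(x,y)\rho(dy),\qquad \langle u,Wu\rangle=\iint W\,u\otimes u\,d\alpha^{\otimes2}.$$

By Schur's test, $\|W\|$ bounds the operator norm on $L^2(\alpha)$. The Gibbs measure and the free energy are

$$\mu_N=\mu_N^W\propto e^{-\frac1N\sum_{i<j}W(x_i,x_j)}\alpha^{\otimes N},\qquad \mathcal F(\rho)=H(\rho|\alpha)+\tfrac12\rho(W\rho),$$

where $H$ is relative entropy. A probability measure $\rho$ is *stationary* if $\rho\propto e^{-W\rho}\alpha$.

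> **Condition (S).** There is exactly one stationary measure $\rho_*$, and there is $c>0$ such that
> $$\mathsf h(\psi):=\int\psi^2d\rho_*+\iint W\,\psi\otimes\psi\,d\rho_*^{\otimes2}\ \ge\ c\int\psi^2d\rho_*\quad\text{for all }\psi\in L^2_0(\rho_*).$$

Here $L_0^2$ is the mean-zero subspace. We apply this with $\alpha\propto e^{-V}dx$ and $W(x,y)=W(x-y)$, where $W=\beta g+w$ and $\beta\ge0$, in two models. The temperature is absorbed into $V,w,\beta$, whose sizes are arbitrary.

**Model (T).** $E=\mathbb T^d$, the functions $V,w$ are smooth, and $w$ is even. With $\mathsf p_t$ the heat kernel,
$$g=\int_0^1t^{a-1}\mathsf p_t\,dt,\qquad a=\frac{d-s}2,\qquad 0\le s\le d-2.$$
Up to a constant factor and a smooth function, $g$ is the periodic Riesz kernel. The Coulomb case is $s=d-2$. We call $\beta>0$, $s=d-2$, $d\ge5$ the *exceptional case*.

**Model (R).** $E=\mathbb R^3$, $g=|x|^{-1}$ and $s=1$. The function $w$ is smooth and even, vanishes at infinity, and has bounded first and second derivatives. The potential $V$ is smooth, and for some $\gamma\ge2$,
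$$x\cdot\nabla V\ge c|x|^\gamma-C,\qquad|\nabla^2V|\le C(1+|x|)^{\gamma-2}.$$
Double wells are allowed.

If $\beta=0$, both models are allowed in any dimension $d\geq1$, and we set $s=0$ and $g=0$.

### 1.3 Results

**Theorem 1.** *In models (T) and (R), outside the exceptional case, (S) holds if and only if there is $C$ such that, for all large $N$ and all bounded Lipschitz $f$,*
$$\operatorname{Ent}_{\mu_N}f^2\le C\int|\nabla f|^2d\mu_N.\tag{3}$$
*In the exceptional case, (S) implies a uniform Poincaré inequality.*

Condition (S) is automatic when $W$ is positive semidefinite on measures of mass zero. Indeed $\mathsf h(\psi)\ge\int\psi^2d\rho_*$, and two stationary measures satisfy
$$H(\rho|\rho')+H(\rho'|\rho)=-\iint W\,d(\rho-\rho')^{\otimes2}\le0.$$
Existence is shown in Section 2. Thus **the Coulomb gases on $\mathbb T^2,\mathbb T^3,\mathbb T^4$ and $\mathbb R^3$ satisfy a uniform LSI at every temperature**, for every $V$ as above.

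For the dynamics, define the modulated energy and the rate
$$\mathcal U^G_\rho=\frac1N\sum_{i<j}G(x_i,x_j)-\sum_iG\rho(x_i)+\frac N2\rho(G\rho),\qquad
\delta_N=\begin{cases}1&s<d/2,\\ \log N&s=d/2,\\ N^{2-d/s}&s>d/2.\end{cases}$$
Let $P_t$ be the law of (1), and put $\mathcal H_0=H(P_0|\rho_0^{\otimes N})+\mathbb E_{P_0}\mathcal U_{\rho_0}^{\beta g}$. For $P_0=\rho_0^{\otimes N}$ one has $\mathcal H_0\le0$.

**Theorem 2.** *Consider model (T).*

*(i) Assume (S), and let $\rho_0$ be a smooth positive density. There are $C,c>0$ such that, for all large $N$, all $P_0$ with $\mathcal H_0<\infty$, and all $t\ge0$,*
$$H(P_t|\rho_t^{\otimes N})\le C\big(e^{-ct}\max(\mathcal H_0,0)+\delta_N\big).\tag{4}$$
*In the exceptional case this holds without the factor $e^{-ct}$.*

*(ii) If $s<d/2$, then (S) holds if and only if, for every smooth positive $\rho_0$ and $P_0=\rho_0^{\otimes N}$,*
$$\limsup_{N\to\infty}\ \sup_{t\ge0}H(P_t|\rho_t^{\otimes N})<\infty.$$

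*(iii) If $s>d/2$ and (S) holds, then $\sup_tH(P_t|\rho_t^{\otimes N})\ge c\,\delta_N$ for large $N$. So the rate in (4) is optimal.*

The entropy in (4) is not divided by $N$. For $s<d/2$ and independent initial data, superadditivity and Pinsker's inequality give the rate $N^{-1/2}$ of [DEGZ] for each fixed marginal.

For $V=0$, (S) says that the uniform law is the only stationary state and that $1+\widehat W(k)>0$ for $k\ne0$. Theorem 2 therefore answers the periodic version of the question in [DEGZ], at the optimal entropic rate.

Both theorems rest on a statement with no differential structure. Let $\mathbb E_i,\operatorname{Var}_i,\operatorname{Ent}_i$ refer to the conditional law of $x_i$ given the other coordinates. A measure $\mu$ satisfies *approximate tensorization* AT($C$) if
$$\operatorname{Ent}_\mu f\le C\sum_i\mathbb E_\mu\operatorname{Ent}_if\qquad\text{for all }f\ge0\text{ with }f\log f\in L^1(\mu).$$

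Call a kernel $W$ *admissible* if:

- **(A1)** $W$ is bounded below, and $\|(W-M)_+\|\to0$ as $M\to\infty$.
- **(A2)** There is $B$ such that, for each $\varepsilon>0$, some measurable $\phi:E\to\mathbb R^n$ with $|\phi|\le B$ satisfies
$$\langle u,Wu\rangle+\Big|\int\phi u\,d\alpha\Big|^2\ge-\tfrac14\|u\|_1^2-\varepsilon\|u\|_2^2\qquad\text{for all }u\in L^2(\alpha).$$
The dimension $n$ may depend on $\varepsilon$.

Both models are admissible. So is every periodic Riesz kernel with $0\le s<d$ plus any continuous kernel (Section 2).

**Theorem 3.** *Let $W$ be admissible. Then (S) holds if and only if there is $C$ such that $\mu_N$ satisfies AT($C$) for all large $N$.*

*Moreover, under (S), for each $b$ there are $\varepsilon,C>0$ such that $\mu_N^{W'}$ satisfies AT($C$) whenever $N\ge1/\varepsilon$, $W'\ge-b$ and $\|W'-W\|\le\varepsilon$.*

**What is new.** The results give a necessary and sufficient condition for singular interactions with an arbitrary smooth attractive part. They remove the small-coupling assumption from the three-dimensional Coulomb LSI and extend that inequality to $\mathbb R^3$. They also pass the threshold $W\in L^2$, both for the LSI and for the optimal rate of chaos.

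**Limitations.** Our constants are not explicit, and we do not identify the limit of the LSI constants. Theorem 2 is proved only on the torus. We do not prove (3) in the exceptional case or for $s>d-2$.

**Method.** We prove tensorization directly, without comparison with a product measure. Partition function bounds then follow from it. The main step is that any $m$ particles, given all the others, satisfy entropy subadditivity with constant $1+O(m/N)$.

We use the Bochner identity of [BCDP], combined with positive definiteness as in [KKO]. The passage from variance under tilts to entropy, and the recursion over conditionings, are inspired by [AJKPV, CLV]. For singular kernels we control only bounded tilts, so a further argument is needed. Attraction is handled by the Gaussian decomposition of [BB, BBD]. The dynamics uses the modulated free energy of [BJW, RS].

## 2. Preliminaries

We use the following standard facts; see [BGL].

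**(F1)** Entropy inequality: $\mathbb E_PF\le H(P|Q)+\log\mathbb E_Qe^F$.

**(F2)** Multiplying a density by a factor in $[1/C,C]$ changes the LSI, Poincaré and AT constants by a bounded factor. For AT, use that $\mathbb E\operatorname{Ent}_if$ is the infimum of $\mathbb E[f\log(f/r)-f+r]$ over positive $r$ not depending on $x_i$.

**(F3)** A defective inequality $\operatorname{Ent}f^2\le C\mathbb E|\nabla f|^2+C\mathbb Ef^2$ and a Poincaré inequality imply an LSI, with a constant depending only on theirs (Rothaus).

**(F4)** If $\operatorname{Ent}e^{tF}\le\sigma t^2\mathbb Ee^{tF}$ for all $t$, then $\log\mathbb Ee^{t(F-\mathbb EF)}\le\sigma t^2$ (Herbst).

**(F5)** If $\int u^2dx=1$ on a torus or on a ball of radius at least one, then $\int u^2\log u^2\le C(1+\int|\nabla u|^2)$, with $C$ depending only on the dimension. On $\mathbb R^n$ one can take $C=1$ for every $n$.

For $u=fe^{-\Phi/2}$, integration by parts gives the ground state identity
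$$\int_\Omega|\nabla f|^2e^{-\Phi}=\int_\Omega|\nabla u|^2+\int_\Omega\Big(\tfrac14|\nabla\Phi|^2-\tfrac12\Delta\Phi\Big)u^2+\tfrac12\int_{\partial\Omega}u^2\partial_n\Phi.\tag{5}$$

**Stationary measures exist under (A1).** By Jensen's inequality, $\int e^{-W\rho}d\alpha\ge e^{-\|W\|}$. So the map sending $\rho$ to the normalization of $e^{-W\rho}\alpha$ takes values in a fixed set $\{\rho\le D\alpha\}$. This set is convex and weakly compact in $L^2(\alpha)$. The map is weakly continuous on it by dominated convergence, so it has a fixed point. Every stationary measure has a density with respect to $\alpha$ that is bounded above and away from zero.

**The models are admissible.** Condition (A1) holds because $g$ is locally integrable and $\alpha$ has a bounded density. As $g$ is positive semidefinite, only $w$ matters for (A2).

On the torus, a continuous kernel is uniformly within $1/4$ of a finite sum $\sum_l\pm\phi_l(x)\phi_l(y)$. Take $\phi=(\phi_l)$.

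On $\mathbb R^d$, choose an even Schwartz function $w_1$ uniformly within $1/4$ of $w$. Its Fourier integral has Riemann sums $\sum c_l\cos(\xi_l\cdot(x-y))$ with $\sum|c_l|$ bounded. They converge boundedly and pointwise, hence in $L^2(\alpha^{\otimes2})$. Take $\phi=(|c_l|^{1/2}\cos\xi_l\cdot x,\ |c_l|^{1/2}\sin\xi_l\cdot x)_l$.

## 3. Almost positive kernels

Fix $A,D\ge1$ and a kernel $G\ge0$ with $\|G\|\le A$. Put $k=e^{-G/N}$ and $K=N(1-k)$, so that $0\le K\le G$. Assume
$$N\ge1/\varepsilon,\qquad\langle u,Ku\rangle\ge-\tfrac14\|u\|_1^2-\varepsilon\|u\|_2^2\quad\text{for all }u\in L^2(\alpha).\tag{6}$$
For $m\le N$, an *$(m,D)$-system* is a probability measure
$$\mu\propto\prod_{i<j\le m}k(x_i,x_j)\prod_{i\le m}\alpha_i(dx_i),$$
where the $\alpha_i\le D\alpha$ are probability measures. Put $\tau=m/N$. In this section $\mu_i$ and $P_i$ denote marginals.

**Proposition 4.** *There are $\varepsilon_0,C>0$, depending only on $A$ and $D$, such that if (6) holds with $\varepsilon\le\varepsilon_0$, every $(m,D)$-system satisfies:*

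*(a) $\operatorname{Var}_\mu f\le(1+C\tau)\sum_i\mathbb E\operatorname{Var}_if$;*

*(b) $\sum_iH(P_i|\mu_i)\le(1+C\tau)H(P|\mu)$ for every $P$;*

*(c) AT($C$).*

*Proof.* We will apply (a) and (b) with larger values of $D$. This happens finitely often, and we decrease $\varepsilon_0$ accordingly.

Let $c_i(y)=\prod_{j\ne i}k(y,x_j)\le1$ and $Z_i=\int c_i\,d\alpha_i$. The conditional law of $x_i$ is $c_i\alpha_i/Z_i$. By Jensen's inequality,
$$\int c_i\,d\lambda\ge e^{-AD'\tau}\quad\text{for every probability measure }\lambda\le D'\alpha.\tag{7}$$
In particular $Z_i\ge e^{-AD\tau}$, so $\mu_i\le e^{AD\tau}\alpha_i$. Also
$$\frac{d\mu_i}{d\alpha_i}(y)\ge\mathbb Ec_i(y)\ge\exp\Big(-\frac1N\sum_{j\ne i}G\mu_j(y)\Big).$$
Hence
$$e^{-C\tau}\alpha_i\le\mu_i\le e^{C\tau}\alpha_i,\qquad c_i\alpha_i/Z_i\le e^{C\tau}\mu_i.\tag{8}$$

**Proof of (a).** Let $\nabla_i^yf$ be the change in $f$ when $x_i$ is replaced by $y$. Define
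$$L_if=\int c_i(y)\nabla_i^yf\,\alpha_i(dy)=Z_i(\mathbb E_if-f),\qquad L=\sum_iL_i.$$
These operators are bounded and self-adjoint, and
$$\mathcal D:=-\mathbb E[fLf]=\sum_i\mathbb E[Z_i\operatorname{Var}_if],\qquad\mathbb E(L_if)^2=\mathbb E[Z_i^2\operatorname{Var}_if].$$

For $i\ne j$, consider the measure $\mu(dx)\,c_i(y)c_j(z)k(y,z)\,\alpha_i(dy)\alpha_j(dz)$. Its factors linking $x_i,y$ with $x_j,z$ are
$$k(x_i,x_j)\,k(y,x_j)\,k(x_i,z)\,k(y,z).$$
It is therefore invariant under each of the swaps $x_i\leftrightarrow y$ and $x_j\leftrightarrow z$. Averaging $\nabla_i^yf\,\nabla_j^zf$ over these swaps gives $\frac14(\nabla_i^y\nabla_j^zf)^2\ge0$. Writing $1=k(y,z)+K(y,z)/N$, we obtain
$$\mathbb E[L_if\,L_jf]\ge\frac1N\mathbb E\langle u_i,Ku_j\rangle,\qquad u_i(y)=c_i(y)\,\nabla_i^yf\,\frac{d\alpha_i}{d\alpha}(y).$$

By Cauchy–Schwarz, $\mathbb E\|u_i\|_1^2\le2\mathbb E(L_if)^2$. Also $\sum_i\mathbb E\|u_i\|_2^2\le2D\mathcal D$. Apply (6) to $\sum_iu_i$ and subtract the diagonal terms, each of which is at most $A\|u_i\|_2^2$. This gives
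$$\mathbb E(Lf)^2\ge\Big(1-\frac\tau2\Big)\sum_i\mathbb E(L_if)^2-2D\Big(\varepsilon\tau+\frac AN\Big)\mathcal D\ \ge\ \lambda_0\mathcal D,$$
where $\lambda_0=(1-\tau/2)e^{-AD\tau}-2D(\varepsilon\tau+A/N)$.

For small $\varepsilon_0$ we have $\lambda_0\ge e^{-AD}/4$. Since $1/N\le\tau$, we also have $\lambda_0\ge1-C\tau$. Thus $1/\lambda_0\le1+C\tau$. The null space of $L$ consists of constants, because $\mu$ is equivalent to a product measure. The spectral theorem gives $\lambda_0\operatorname{Var}f\le\mathcal D$, which proves (a).

**Proof of (b).** We first show that, for all $q_i\ge0$ with $\mu_i(q_i)=1$,
$$\log\mathbb E\prod_iq_i(x_i)\le C\tau\sum_i\operatorname{Ent}_{\mu_i}q_i.\tag{9}$$

*Bounded densities.* Suppose that all $q_i\le4$. For $0\le t<1$ put
$$q_i^t=1+t(q_i-1),\qquad v_i=\frac{q_i-1}{q_i^t},\qquad\Lambda(t)=\log\mathbb E\prod_i q_i^t.$$
By (8), the tilted measure $\mu^t\propto\prod q_i^t\,\mu$ is an $(m,D')$-system with $D'$ depending only on $A,D$. Its marginals satisfy $\mu^t_i\le Cq_i^t\mu_i$. By (a),
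$$\Lambda''(t)=\operatorname{Var}_{\mu^t}\Big(\sum_iv_i\Big)-\sum_i\mathbb E_{\mu^t}v_i^2\le C\tau\sum_i\mathbb E_{\mu^t}v_i^2\le C\tau\sum_i\int\frac{(q_i-1)^2}{q_i^t}d\mu_i.$$
Now $\Lambda(0)=\Lambda'(0)=0$, and
$$\int_0^1\frac{(1-t)(q-1)^2}{1+t(q-1)}dt=q\log q-q+1=:\Theta(q).$$
Taylor's formula gives (9).

*General densities.* Put $a_i=\int(q_i-2)_+d\mu_i$. Since $(q-2)_+\le2\Theta(q)$, we have $a_i\le2\operatorname{Ent}_{\mu_i}q_i$. Define
$$\tilde q_i=\frac{q_i\wedge2}{1-a_i}\ \text{ if }a_i\le\tfrac12,\qquad\tilde q_i=1\ \text{ otherwise.}$$
Then $\tilde q_i\le4$ and $\mu_i(\tilde q_i)=1$. Moreover
$$\operatorname{Ent}_{\mu_i}\tilde q_i\le2\int\Theta(q_i\wedge2)d\mu_i\le2\operatorname{Ent}_{\mu_i}q_i.$$
We claim that, for every value of the other coordinates,
$$\mathbb E_iq_i\le(1+C\tau a_i)\,\mathbb E_i\tilde q_i.\tag{10}$$
If $a_i>1/2$, this follows from $\mathbb E_iq_i\le e^{C\tau}$. Otherwise (8) gives
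$$\mathbb E_iq_i\le(1-a_i)\mathbb E_i\tilde q_i+a_ie^{C\tau},$$
while (8) and (7), with $\lambda=\tilde q_i\mu_i$, give $\mathbb E_i\tilde q_i\ge e^{-C\tau}$. This proves (10).

Using (10) to replace the factors one at a time, we get
$$\mathbb E\prod_i q_i\le e^{C\tau\sum_i a_i}\,\mathbb E\prod_i\tilde q_i.$$
So (9) follows from the bounded case.

*Conclusion.* Assume $H(P|\mu)<\infty$, and write $\kappa=C\tau$ for the constant in (9). Let $f_i=dP_i/d\mu_i$, $q_i=1-\theta+\theta f_i$ with $0<\theta\le1$, and $I_i=\int f_i\log q_i\,d\mu_i$.

Concavity of the logarithm gives $I_i\ge\theta H(P_i|\mu_i)$. Since $\int\log q_i\,d\mu_i\le0$, we also have $\operatorname{Ent}_{\mu_i}q_i\le\theta I_i$. If $\kappa\theta<1$, then (F1) and (9) give
$$H(P|\mu)\ge(1-\kappa\theta)\sum_iI_i\ge\theta(1-\kappa\theta)\sum_iH(P_i|\mu_i).$$
The choice $\theta=\min(1,1/(2\kappa))$ gives (b) with constant $1+4\kappa$.

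**Proof of (c).** By (7), the conditional law of any $l$ coordinates given the rest is an $(l,De^{AD})$-system. Let $C_l$ be the best AT constant valid for all these laws. Then $C_1\le1$. For such a law with $l\ge2$, the chain rule and (b) give
$$\begin{aligned}l\operatorname{Ent}f&=\sum_i\operatorname{Ent}\big(\mathbb E[f|x_i]\big)+\sum_i\mathbb E\operatorname{Ent}(f|x_i)\\&\le\Big(1+\frac{Cl}N\Big)\operatorname{Ent}f+(l-1)C_{l-1}\sum_j\mathbb E\operatorname{Ent}_jf.\end{aligned}$$
Thus $C_l\le(1-2C/N)^{-1}C_{l-1}$, and $C_m\le e^{4C}$ once $N\ge4C$. ∎

To check (6) we will use the elementary bound, valid for $G,G'\ge0$ and $M>0$,
$$\|N(1-e^{-G'/N})-G\|\le\|G'-G\|+\|(G-M)_+\|+M^2/N.\tag{11}$$

## 4. Condition (S) implies tensorization

Assume (S), and enlarge $b$ so that $b\ge0$ and $W\ge-b$. It suffices to consider an arbitrary sequence $N\to\infty$ with kernels $W_N\ge-b$ such that $\|W_N-W\|\to0$, and to show that the AT constants of $\mu_N^{W_N}$ are eventually bounded. Write $S_\psi=\sum_i\psi(x_i)$.

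### Step 1: decomposition

Put $A=\|W\|+1+b+2B^2$ and $D=e^{2B(B+1)}$. Choose $\phi$ from (A2) with $\varepsilon=\varepsilon_0(A,D)/2$, and set
$$G_N(x,y)=W_N(x,y)+\phi(x)\cdot\phi(y)+b+B^2\ge0.$$
Define $G$ in the same way from $W$. By (11), $K_N=N(1-e^{-G_N/N})$ satisfies $\|K_N-G\|\to0$. So for large $N$, Proposition 4 applies uniformly in $|h|\le B+1$ to
$$\mu^h\propto\exp\Big(h\cdot S_\phi-\frac1N\sum_{i<j}G_N(x_i,x_j)\Big)\alpha^{\otimes N}.$$

Consider the joint law
$$\Pi(dx,dh)\propto\mathbf 1_{|h|\le B+1}\exp\Big(-\frac N2|h|^2+h\cdot S_\phi-\frac1N\sum_{i<j}G_N(x_i,x_j)\Big)\alpha^{\otimes N}(dx)\,dh.$$
Since $|S_\phi|/N\le B$, the truncated Gaussian integral in $h$ is a constant times $e^{|S_\phi|^2/2N}$, up to a factor in $[1/2,1]$ for large $N$. Also
$$\frac{|S_\phi|^2}{2N}=\frac1N\sum_{i<j}\phi(x_i)\cdot\phi(x_j)+O(1).$$
By (F2), it therefore suffices to prove AT for the $x$-marginal $\mu'$ of $\Pi$.

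The $h$-marginal is $\nu\propto e^{-N\Psi_N}$ on the ball, where
$$\nabla\Psi_N(h)=h-\frac1N\mathbb E_{\mu^h}S_\phi,\qquad\nabla^2\Psi_N(h)=I-\frac1N\operatorname{Cov}_{\mu^h}(S_\phi).$$
The Hessian is uniformly bounded by Proposition 4(a). The gradient points outward on the boundary.

### Step 2: almost critical points

**Claim.** *Suppose that $\nabla\Psi_N(h_N)\to0$ along a subsequence. Then, along it, $h_N\to h_*:=\rho_*(\phi)$, and the least eigenvalue of $\nabla^2\Psi_N(h_N)$ has a positive lower limit.*

We work under $\mu^{h_N}$. The one-particle marginals have uniformly bounded densities. Passing to a further subsequence, assume that they converge weak-$*$ in $L^\infty(\alpha)$ to some $\rho$, and that $h_N\to h$.

For each $y$,
$$\mathbb E\Big|\frac1N\sum_{j\ge2}G_N(y,x_j)-G\rho(y)\Big|\to0.$$
To see this, replace $G_N$ by $G\wedge M$ at a cost $C\|G_N-G\wedge M\|$, and bound the variance by Proposition 4(a).

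By dominated convergence, the conditional law of $x_1$ converges in total variation, in probability, to the normalization of $e^{h\cdot\phi-G\rho}\alpha$. Taking expectations shows that this measure is $\rho$. The hypothesis gives $h=\rho(\phi)$, so $\rho\propto e^{-W\rho}\alpha$. Hence $\rho=\rho_*$ and $h=h_*$.

Next we compute the limiting covariance. Let $(\cdot,\cdot)$ be the inner product of $L^2_0(\rho_*)$. Let $T\psi$ be $G(\psi\rho_*)$ minus its $\rho_*$-mean. Then
$$(\psi,(1+T)\psi)=\mathsf h(\psi)+|\rho_*(\psi\phi)|^2.$$
By (S), the bounded operator $1+T$ is invertible, and for some $c_1>0$,
$$|\rho_*(\psi\phi)|^2\le(1-c_1)(\psi,(1+T)\psi).\tag{12}$$

Fix a bounded $\psi\in L^2_0(\rho_*)$. Then $T\psi$ is bounded. Put $R_i=\mathbb E_i\psi(x_i)+S_{T\psi}/N$. For $j\ne i$, let $\pi$ be the conditional law of $x_i$ with the interaction with $x_j$ deleted. It does not depend on $x_j$, it has bounded density, and it is within $O(1/N)$ of the true conditional law in total variation. Since $e^{-G_N/N}=1-K_N/N$,
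$$\mathbb E_i\psi(x_i)=\pi(\psi)-\frac1N\operatorname{Cov}_\pi\big(\psi,K_N(\cdot,x_j)\big)+O(N^{-2}).$$
Uniformly in $x_j$, this covariance differs from $G(\psi\rho_*)(x_j)$ by at most
$$C\big(\|K_N-G\|+\|(G-M)_+\|+M\|\pi-\rho_*\|_{TV}\big).$$
Therefore $\mathbb E\operatorname{Var}_jR_i=o(N^{-2})$, uniformly in $j\neq i$ by exchangeability. Also $\mathbb E\operatorname{Var}_iR_i=O(N^{-2})$. Proposition 4(a) gives $\operatorname{Var}R_i=o(1/N)$, so $\operatorname{Var}\sum_iR_i=o(N)$.

With $\chi=(1+T)\psi$, we have
$$S_\chi=\sum_i\big(\psi(x_i)-\mathbb E_i\psi(x_i)\big)+\sum_iR_i.$$
Take the covariance with $S_\chi$, and use $\operatorname{Var}S_\chi\le CN(\chi,\chi)$. This gives
$$\frac1N\operatorname{Var}S_\chi=\mathbb E\operatorname{Cov}_1\big(\chi(x_1),\psi(x_1)\big)+o(1)\longrightarrow(\chi,(1+T)^{-1}\chi).$$
Such $\chi$ are dense in $L^2_0(\rho_*)$. The same variance bound extends the limit to all $\chi\in L^2_0(\rho_*)$.

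Take $\chi=e\cdot(\phi-h_*)$ with $|e|=1$, and $\psi=(1+T)^{-1}\chi$. The limit is $\sigma=(\chi,\psi)=e\cdot\rho_*(\psi\phi)$. By (12), $\sigma^2\le(1-c_1)\sigma$. So $\sigma\le1-c_1$, and the Claim follows.

### Step 3: an LSI for $\nu$

This is a low-temperature estimate of the kind studied in [CS]. Let $\hat h_N$ minimize $\Psi_N$ on the ball. It is a critical point, and $|\hat h_N|\le B$. For large $N$,
$$|\nabla\Psi_N(h)|\ge c|h-\hat h_N|\quad\text{on the ball.}$$
Otherwise there are $h_N\ne\hat h_N$ with $|\nabla\Psi_N(h_N)|=o(|h_N-\hat h_N|)$. By the Claim both points tend to $h_*$. Since the Hessian is bounded, the gradient tends to zero on the segment between them. The mean value theorem gives points of the segment where a second directional derivative tends to zero. This contradicts the Claim.

Set $y=\sqrt N(h-\hat h_N)$ and $\Phi(y)=N(\Psi_N(h)-\Psi_N(\hat h_N))$. The domain is a ball containing $\{|y|\le\sqrt N\}$. We have
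$$|\nabla^2\Phi|\le C,\qquad|\Phi|\le C|y|^2,\qquad|\nabla\Phi|\ge c|y|,\qquad\partial_n\Phi\ge0.$$
With $u=fe^{-\Phi/2}$ and $\mathcal E=\int|\nabla f|^2e^{-\Phi}$, identity (5) gives
$$\int|\nabla u|^2+\int|y|^2u^2\le C\Big(\mathcal E+\int u^2\Big).\tag{13}$$

Hence $\int u^2\le C\mathcal E+C\int_{|y|\le R}u^2$ for a fixed $R$. Taking $f=1$ shows that $\int e^{-\Phi}\asymp1$. Subtracting from $f$ its average on $\{|y|\le R\}$, and using the Poincaré inequality of that ball, gives a uniform Poincaré inequality.

Since $\int f^2\log f^2\,e^{-\Phi}=\int u^2\log u^2+\int\Phi u^2$, (13) and (F5) give a uniform defective LSI. By (F3) and scaling,
$$\operatorname{Ent}_\nu F\le\frac CN\int\frac{|\nabla F|^2}Fd\nu.\tag{14}$$

### Step 4: conclusion

By truncation, assume that $f$ is bounded above and away from zero. Put $F(h)=\mathbb E_{\mu^h}f$ and $P=f\mu^h/F$. Then $\nabla F/F=\sum_i(P_i-\mu_i^h)(\phi)$. By Pinsker's inequality and Proposition 4(b),
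$$\frac{|\nabla F|^2}F\le CNF\sum_iH(P_i|\mu^h_i)\le CN\operatorname{Ent}_{\mu^h}f.$$
Using (14) and Proposition 4(c),
$$\begin{aligned}\operatorname{Ent}_{\mu'}f&=\operatorname{Ent}_\nu F+\int\operatorname{Ent}_{\mu^h}f\,d\nu\\&\le C\sum_i\mathbb E_\Pi\operatorname{Ent}\big(f\,|\,h,(x_j)_{j\ne i}\big)\le C\sum_i\mathbb E_{\mu'}\operatorname{Ent}_if.\end{aligned}$$
The last step is Jensen's inequality. This proves sufficiency and the perturbation statement in Theorem 3. ∎

## 5. Partition functions, and necessity of (S)

Define
$$Z^G_\rho=\mathbb E_{\rho^{\otimes N}}e^{-\mathcal U_\rho^G},\qquad Q_\rho^G=e^{-\mathcal U^G_\rho}\rho^{\otimes N}/Z^G_\rho.$$
Thus $Q^G_\rho$ is the Gibbs measure with kernel $G$ and one-body measure proportional to $e^{G\rho}\rho$. In particular, $Q_\rho^W=\mu_N$ for every stationary $\rho$.

**Lemma 5.** *Suppose that $G\ge-b$, $\|G\|\le b$, $\rho\le b\alpha$, and that $Q_\rho^G$ satisfies AT($b$). Then*
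$$|\log Z_\rho^G|+H(\rho^{\otimes N}|Q^G_\rho)\le C(b)\big(1+\|\min(G^2,N|G|)\|\big).$$

*Proof.* Let $\bar G(x,y)=G(x,y)-G\rho(x)-G\rho(y)+\rho(G\rho)$, so that $\bar G\rho=0$. The function $\bar{\mathcal U}=\frac1N\sum_{i<j}\bar G(x_i,x_j)$ differs from $\mathcal U_\rho^G$ by $O(1)$. By (F2) we may work with the corresponding $\bar Z$ and $\bar Q$.

We have $H(\rho^{\otimes N}|\bar Q)=\log\bar Z$. Apply AT to $d\rho^{\otimes N}/d\bar Q$, and then use Jensen's inequality:
$$\begin{aligned}0\le\log\bar Z&\le CN\,\mathbb E_{\rho^{\otimes N}}\log\int e^{-\frac1N\sum_{j\ge2}\bar G(y,x_j)}\rho(dy)\\&\le CN^2\sup_y\log\int e^{-\bar G(y,z)/N}\rho(dz).\end{aligned}$$
Conclude using $\bar G\rho=0$ and $e^{-r}-1+r\le C\min(r^2,|r|)$ for $r$ bounded below. ∎

In the two models we use smooth approximations of $g$:
$$g_\eta=\int_\eta^1t^{a-1}\mathsf p_t\,dt\ \text{ in (T)},\qquad g_\eta=(|x|^2+\eta)^{-1/2}\ \text{ in (R)}.$$
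Put $W_\eta=\beta g_\eta+w$. Then $0\le g_\eta\uparrow g$ and $\|g_\eta-g\|\to0$ as $\eta\downarrow0$.

**Lemma 6.** *In model (T) or (R), suppose that either*

*(a) $G=\beta g_\eta$ and $\rho\le b\alpha$ for a fixed $b$; or*

*(b) (S) holds, $G=W_\eta$, and $\|\log(d\rho/d\rho_*)\|_\infty$ is sufficiently small.*

*Then, uniformly in such $\rho$, small $\eta\ge0$ and large $N$, the measure $Q=Q_\rho^G$ satisfies AT($C$), and*
$$|\log Z_\rho^G|+H(\rho^{\otimes N}|Q)\le C\delta_N.$$
*Moreover, for every $P$ and every kernel with $|J|\le1+\beta g_\eta$,*
$$|\mathbb E_P\mathcal U_\rho^J|+H(P|\rho^{\otimes N})\le C\big(H(P|Q)+\delta_N\big).\tag{15}$$

*Proof.* Let $G'=G+\theta J$ with $|\theta|\le\theta_0\le1$. These kernels are uniformly bounded below. We claim that $Q_\rho^{G'}$ satisfies AT($C$) if $\theta_0$ is small.

In case (a), $G'+1\ge0$ is close in norm to the positive semidefinite kernel $\beta g+1$. The one-body measure is at most $D\alpha$, with $D$ independent of $\theta_0$. Apply (11) and Proposition 4.

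In case (b), the one-body measure is proportional to $e^r\alpha$, where $r=G'\rho-W\rho_*+\log(d\rho/d\rho_*)$ is uniformly small. Apply Section 4 to the kernel $G'(x,y)-\frac N{N-1}(r(x)+r(y))$.

Integrating $\min(g^2,Ng)$ near the origin gives $\|\min(G'^2,N|G'|)\|\le C\delta_N$. Lemma 5 now gives the first bound, and also $|\log Z^{G'}_\rho|\le C\delta_N$. By (F1),
$$\mp\theta_0\mathbb E_P\mathcal U_\rho^J\le H(P|Q)+\log\big(Z_\rho^{G\pm\theta_0J}/Z_\rho^G\big).$$
Finally, $H(P|\rho^{\otimes N})=H(P|Q)-\mathbb E_P\mathcal U^G_\rho-\log Z^G_\rho$, and $|G|\le C(1+\beta g_\eta)$. ∎

We also need the standard bound
$$\mathbb E_P|\nabla\mathcal U_\rho^w|^2\le C\big(1+H(P|\rho^{\otimes N})\big).\tag{16}$$
Indeed, $\nabla_i\mathcal U^w_\rho=\frac1N\sum_{j\ne i}\nabla w(x_i-x_j)-\nabla w*\rho(x_i)$. Hoeffding's inequality, conditionally on $x_i$, gives $\mathbb E_{\rho^{\otimes N}}\exp(cN|\nabla_i\mathcal U_\rho^w|^2)\le C$. Apply (F1) and sum over $i$.

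**Necessity in Theorems 1 and 3.** Uniform AT and uniform LSI each imply the following two properties.

1. $H(\rho^{\otimes N}|\mu_N)=o(N)$ for every stationary $\rho$.
2. For all $\psi$ in a measure-determining class of bounded functions, $\log\mathbb E_{\mu_N}e^{t(S_\psi-\mathbb ES_\psi)}\le C_\psi Nt^2$.

Under AT, property 1 follows from Lemma 5 and (A1). Property 2 follows from (F4) and Hoeffding's bound $\operatorname{Ent}_ie^{tS_\psi}\le t^2\|\psi\|_\infty^2\mathbb E_ie^{tS_\psi}$.

Under (3), property 2 follows from (F4) for bounded Lipschitz $\psi$. For property 1, let $Q=Q_\rho^{\beta g}$, so that $dQ/d\mu_N\propto e^{\mathcal U_\rho^w}$. By (3), (16) and Lemma 6(a),
$$H(Q|\mu_N)\le C\,\mathbb E_Q|\nabla\mathcal U^w_\rho|^2\le C\delta_N.$$
Lemma 6(a) then gives
$$H(\rho^{\otimes N}|\mu_N)=H(\rho^{\otimes N}|Q)+H(Q|\mu_N)+\mathbb E_{\rho^{\otimes N}}\mathcal U_\rho^w-\mathbb E_Q\mathcal U_\rho^w\le C\delta_N=o(N).$$

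Now let $\rho$ be stationary, and let $\rho'$ have bounded density with respect to $\alpha$. By property 1,
$$N^{-1}H(\rho'^{\otimes N}|\mu_N)\to\mathcal F(\rho')-\mathcal F(\rho).$$
Apply property 2 and (F1) to both $\rho^{\otimes N}$ and $\rho'^{\otimes N}$, and optimize in $t$. This gives
$$|\rho'(\psi)-\rho(\psi)|^2\le4C_\psi\big(\mathcal F(\rho')-\mathcal F(\rho)\big).$$

If $\rho'$ is also stationary, exchanging the roles shows that $\rho'=\rho$. Next take $\rho'=(1+t\chi)\rho$ with $\chi$ bounded and centered, and let $t\to0$. We obtain $\rho(\chi\psi)^2\le2C_\psi\mathsf h(\chi)$, which extends to all $\chi\in L_0^2(\rho)$. So $\mathsf h(\chi)>0$ for $\chi\ne0$.

By (A1), $W$ is an operator-norm limit of Hilbert–Schmidt operators. Thus $\mathsf h$ is the form of the identity plus a compact operator, and strict positivity implies coercivity. This proves (S), and completes the proof of Theorem 3. ∎

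## 6. The log-Sobolev inequality

Assume (S). We prove the inequalities for $\mu_N^{W_\eta}$, uniformly in small $\eta>0$. They pass to the limit $\eta\to0$ at fixed $N$ by dominated convergence.

Up to a bounded factor, each one-particle conditional law is proportional to $e^{-\Phi}$, where
$$\Phi=V+U,\qquad U=g_\eta*\lambda,$$
and $\lambda$ is a finitely supported positive measure of mass at most $\beta$. On the torus we may take $V=0$, by (F2). The use of (5) for these laws follows [BM, GLNW].

**Lemma 7.** *On the torus, these laws satisfy a uniform Poincaré inequality and, outside the exceptional case, a uniform LSI. In (R) they satisfy an LSI uniformly over $\int|y|\,d\lambda\le L$, for each $L$.*

*Proof.* By Jensen's inequality, $\int e^{-\Phi}\asymp1$. Put $u=fe^{-\Phi/2}$ and $\mathcal E=\int|\nabla f|^2e^{-\Phi}$, and normalize $\int u^2=1$.

*Energy bounds on the torus.* Integrating $\Delta\mathsf p_t=\partial_t\mathsf p_t$ by parts in $t$ gives
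$$\Delta g_\eta\le\mathsf p_1-(a-1)g_\eta,\qquad\text{where }a\ge1.\tag{17}$$
By (5), $\int|\nabla u|^2\le\mathcal E+C$. If $a>1$, (5) also gives $\int Uu^2\le C(\mathcal E+1)$.

If $a=1$ and $d\le4$, the same bound follows from $\int g(x-y)u(x)^2dx\le C\|u\|_{H^1}^2$. This is Hardy's inequality for $d=3,4$, and follows from Sobolev's inequality for $d=2$.

*Energy bounds in (R).* Here $\Delta U\le0$, so (5) gives
$$\int|\nabla u|^2+\tfrac14\int|\nabla\Phi|^2u^2\le\mathcal E+C\int(1+|x|)^{\gamma-2}u^2.$$
The assumption on $V$ gives $|x|^\gamma\le C(1+|\nabla\Phi|^2+|x||\nabla U|)$. Moreover
$$|x||\nabla U(x)|\le\int\Big(\frac{|y|}{|x-y|^2}+\frac1{|x-y|}\Big)\lambda(dy).$$
Use Hardy's inequality and absorb the lower power of $|x|$. We obtain
$$\int|\nabla u|^2+\int(|x|^\gamma+U)u^2\le C_L(\mathcal E+1).$$

Outside the exceptional case, these bounds and (F5) control $\int u^2\log u^2+\int\Phi u^2$. This is a defective LSI. By (F3) it remains to prove the Poincaré inequality, which we do in all cases.

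*Poincaré inequality.* Let $\Omega$ be the torus, or a fixed ball so large that $\mathcal E\le1$ implies $\int_\Omega u^2\ge1/2$. Split a function at its Lebesgue median on $\Omega$. It then suffices to prove $\mathcal E\ge c$ when $f\ge0$ vanishes on half of $\Omega$ and $\int u^2=1$.

Suppose $\mathcal E\le1$. Sobolev's inequality bounds $u$ in some $L^r(\Omega)$ with $r>2$. So $u\ge c$ on a subset of $\Omega$ of measure at least $c$. As $\Phi$ is bounded below, $\int_\Omega(f\wedge1)\ge c_0>0$.

The function $\ell=\log(1+U)$ satisfies $\int_\Omega\ell\le C$ and $\Delta\ell\le C-|\nabla\ell|^2$. Testing the last inequality against the square of a cutoff gives $\int_\Omega|\nabla\ell|^2\le C$.

The function $v=(f\wedge1)(1-\ell/M)_+$ vanishes on half of $\Omega$, and $U\le e^M$ on its support. The Lebesgue Poincaré inequality gives
$$c_0-\frac CM\le\int_\Omega v\le C\|\nabla v\|_{L^2(\Omega)}\le C_M\sqrt{\mathcal E}+\frac CM.$$
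A large fixed $M$ gives $\mathcal E\ge c$. ∎

**Sufficiency in Theorem 1, model (T).** Combine Theorem 3 and Lemma 7. In the exceptional case, first linearize AT to obtain tensorization of the variance. The same argument gives a uniform LSI for the measures in Lemma 6(b), outside the exceptional case.

**Sufficiency in Theorem 1, model (R).** Write $\mu_N^{W_\eta}=e^{-\Phi_N}dx$ and $\mathcal E(f)=\mathbb E|\nabla f|^2$. Put
$$M_N=\sum_i|x_i|^\gamma,\qquad U_N=\frac\beta N\sum_{i<j}g_\eta(x_i-x_j).$$
Since $|z\cdot\nabla g_\eta(z)|\le g_\eta(z)$, we have
$$x\cdot\nabla\Phi_N\ge cM_N-CN-U_N.$$
We also have
$$\Delta\Phi_N\le C\sum_i(1+|x_i|)^{\gamma-2},\qquad\Phi_N\le C(M_N+N)+U_N.$$
The first inequality gives $M_N\le C(N+U_N+|\nabla\Phi_N|^2)$. For $u=fe^{-\Phi_N/2}$, Hardy's inequality gives $\int U_Nu^2\le C\int|\nabla u|^2+CN\int u^2$. As in Lemma 7, (5) and then (F5) yield
$$\int|\nabla u|^2+\mathbb E[(M_N+U_N)f^2]+\operatorname{Ent}f^2\le C_1\big(\mathcal E(f)+N\mathbb Ef^2\big).\tag{18}$$

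Fix $L$ with $L^2=2C_1+1$, and distinguish two cases.

- If $f$ is supported in $\{|x|\ge L\sqrt N\}$, then $M_N\ge2C_1N$ on its support. So (18) gives $N\mathbb Ef^2\le\mathcal E(f)$, and hence $\operatorname{Ent}f^2\le2C_1\mathcal E(f)$.
- If $f$ is supported in $\{|x|\le2L\sqrt N\}$, then $\operatorname{Ent}_if^2=0$ unless $\frac1N\sum_{j\ne i}|x_j|\le2L$. Theorem 3 and Lemma 7 give $\operatorname{Ent}f^2\le C\mathcal E(f)$.

Choose $\chi_1,\chi_2$ supported in these two regions, with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_l|^2\le C/N$. Entropy is convex and homogeneous, so for every $f$,
$$\operatorname{Ent}f^2\le\sum_{l=1}^2\operatorname{Ent}(\chi_l^2f^2)\le C\mathcal E(f)+\frac CN\mathbb Ef^2.$$
If $f$ vanishes on a set of probability at least $1/2$, then $\operatorname{Ent}f^2\ge(\log2)\mathbb Ef^2$. Splitting at a median therefore gives a uniform Poincaré inequality for large $N$. Now (F3) proves (3). ∎

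## 7. Dynamics: proof of Theorem 2

When $\beta>0$, the potential of (1) is bounded below and tends to infinity at collisions. By (17), the generator applied to it is at most $CN$. So (1) has a unique global solution without collisions. It is an elliptic diffusion on a connected open set, reversible for $\mu_N$. Hence $P_t\to\mu_N$ as $t\to\infty$ for fixed $N$. These facts are classical when $\beta=0$.

We identify measures with their Lebesgue densities. Put $v_t=\nabla(\log\rho_t+V+W*\rho_t)$, so that $\partial_t\rho_t=\nabla\cdot(\rho_tv_t)$.

**Lemma 8.** *Under (S), equation (2) has a global smooth positive solution, and $\log\rho_t\to\log\rho_*$ exponentially fast in every $C^k$. In particular $\|\nabla v_t\|_\infty\le Ce^{-ct}$.*

*Proof.* Since $s\le d-2$, we have $\nabla W\in L^q$ for some $q>1$. Local existence follows from Duhamel's formula, and positivity from the maximum principle. Since $\Delta W\le C$, for $r\ge2$,
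$$\frac d{dt}\int\rho_t^r\le-2\int|\nabla\rho_t^{r/2}|^2+C_r\int\rho_t^r.$$
Conservation of mass and the Gagliardo–Nirenberg inequality bound each $L^r$ norm uniformly in time. So the drift $\nabla V+\nabla W*\rho_t$ is uniformly bounded. It is also at least as regular as $\rho_t$. Iterating parabolic estimates on unit time intervals gives global existence and uniform $C^k$ bounds.

We have $\frac d{dt}\mathcal F(\rho_t)=-\int|v_t|^2\rho_t$. Hence $\|\rho_tv_t\|_2^2$ is integrable in $t$. It is also Lipschitz in $t$, so it tends to zero. Every limit point of $\rho_t$ is therefore stationary, and $\rho_t\to\rho_*$ in every $C^k$.

Write $\rho_t=(1+\psi)\rho_*$ and $\chi=\log(1+\psi)+W*(\psi\rho_*)$, so that $v_t=\nabla\chi$. For large $t$, (S) and the Poincaré inequality give
$$c\|\psi\|_2^2\le\int\chi\psi\,\rho_*\le C\|v_t\|_2\|\psi\|_2,\qquad\mathcal F(\rho_t)-\mathcal F(\rho_*)\asymp\|\psi\|_2^2.$$
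So the excess free energy and $\|\psi\|_2$ decay exponentially. Interpolation finishes the proof. ∎

**Proof of (i).** Let $P=P_t^\eta$ be the law of (1) with $W$ replaced by $W_\eta$, started from $P_0$. We keep the solution $\rho=\rho_t$ of the unregularized equation. For $G\in\{\beta g_\eta,W_\eta\}$ put
$$q=\rho^{\otimes N}e^{-\mathcal U^G_\rho},\qquad\mathcal H^G=\int P\log\frac Pq=H(P|Q^G_\rho)-\log Z_\rho^G,\qquad I=\mathbb E_P\Big|\nabla\log\frac Pq\Big|^2.$$
The drift of particle $i$ equals $\nabla_i\log q-v_t(x_i)+\xi_i$, where
$$\xi_i=\nabla(W-W_\eta)*\rho(x_i)-\nabla_i\mathcal U_\rho^{W_\eta-G}.$$
With $\mathbf v=(v_t(x_i))_i$, the Fokker–Planck equation gives
$$\frac d{dt}\mathcal H^G=-I+\mathbb E_P\Big[\xi\cdot\nabla\log\frac Pq\Big]+\mathbb E_P\big[\nabla\cdot\mathbf v+\mathbf v\cdot\nabla\log q-\partial_t\log q\big].$$

In the last bracket, the terms coming from $\rho^{\otimes N}$ cancel $\nabla\cdot\mathbf v$. What remains is $(\partial_t-\mathbf v\cdot\nabla)\mathcal U_\rho^G$. Let
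$$J(x,y)=(v_t(x)-v_t(y))\cdot\nabla G(x-y).$$
Then $(\partial_t-v_t\cdot\nabla)G\rho=-J\rho$ and $\frac d{dt}\rho(G\rho)=-\rho(J\rho)$. So the bracket equals $-\mathcal U_\rho^J$, and
$$\frac d{dt}\mathcal H^G\le-\tfrac12I+\tfrac12\mathbb E_P|\xi|^2-\mathbb E_P\mathcal U_\rho^J.\tag{19}$$

The Gaussian bound $\operatorname{dist}(z,0)|\nabla\mathsf p_t(z)|\le C\mathsf p_{2t}(z)$ gives $\operatorname{dist}(z,0)|\nabla g_\eta(z)|\le C(1+g_\eta(z))$. By Lemma 8,
$$|J|\le Ce^{-ct}(1+\beta g_\eta).$$

Choose $t_0$ so that Lemma 6(b) applies to $\rho_t$ for all $t\ge t_0$. Take $G=\beta g_\eta$ before $t_0$ and $G=W_\eta$ after $t_0$. Put $y=\mathcal H^G+C_2\delta_N$. For $C_2$ large, Lemma 6 gives
$$H(P|Q_\rho^G)+\delta_N\le y\le H(P|Q_\rho^G)+C\delta_N,$$
$$H(P|\rho^{\otimes N})\le Cy,\qquad|\mathbb E_P\mathcal U^J_\rho|\le Ce^{-ct}y.$$
Let $r_\eta=CN\|\nabla(W-W_\eta)\|_{L^1}^2$. At fixed $N$ it tends to zero with $\eta$.

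- On $[0,t_0]$, (16) and (19) give $y'\le Cy+r_\eta$.
- At $t_0$, the jump of $y$ is $\mathbb E_P\mathcal U_\rho^w$, which is at most $Cy$ by (15).
- After $t_0$, we have $|\xi|^2\le r_\eta$. The LSI for $Q_\rho^{W_\eta}$ from Section 6 gives
$$y'\le-c(y-C\delta_N)+Ce^{-ct}y+r_\eta.$$

Gronwall's lemma yields
$$H(P_t^\eta|\rho_t^{\otimes N})\le C\big(e^{-ct}y(0)+\delta_N+(1+t)r_\eta\big).$$
In the exceptional case we use only $I\ge0$, so $y'\le Ce^{-ct}y+r_\eta$ after $t_0$. This gives the same bound without the factor $e^{-ct}$.

Now let $\eta\to0$ with $N$ and $t$ fixed. By monotone convergence, $y(0)\to\mathcal H_0+C_2\delta_N$. The drifts converge in $C^1$ on compact sets away from collisions, and the limit process has no collisions. So $P^\eta_t\to P_t$ weakly. Lower semicontinuity of entropy proves (4).

**Proof of (ii).** Sufficiency is (i). For necessity, take $\rho_0=\rho$ stationary. It is smooth and positive because $\nabla W\in L^1$. Letting $t\to\infty$ gives $H(\mu_N|\rho^{\otimes N})\le C$ for large $N$. By superadditivity, the first marginal of $\mu_N$ converges to $\rho$. So the stationary measure is unique.

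Use the notation of the proof of Lemma 5, with $G=W\in L^2$. The limit theorem for degenerate $U$-statistics [S, §5.5.2] states that, under $\rho^{\otimes N}$,
$$\bar{\mathcal U}\ \longrightarrow\ Y=\tfrac12\sum_l\lambda_l(\zeta_l^2-1)\quad\text{in law}.$$
Here the $\zeta_l$ are independent standard Gaussians, and the $\lambda_l\to0$ are the eigenvalues of $\bar W$ on $L^2_0(\rho)$.

The entropy bound makes $d\mu_N/d\rho^{\otimes N}$ uniformly integrable. The same then holds for the comparable variables $e^{-\bar{\mathcal U}}/\bar Z$, which have mean one. Since $\bar Z\ge1$, along a subsequence $1/\bar Z\to\kappa\in[0,1]$, and $\mathbb E[\kappa e^{-Y}]=1$.

Thus $\kappa>0$ and $\mathbb Ee^{-Y}<\infty$. This forces $\lambda_l>-1$ for all $l$. Since $\lambda_l\to0$, (S) follows.

**Proof of (iii).** Letting $t\to\infty$, it suffices to bound $H(\mu_N|\rho_*^{\otimes N})$ from below. Put $r=\epsilon N^{-1/s}$ and $A_l=\bigcup_{j<l}B(x_j,r)$.

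On $A_l$, the conditional density of $x_l$ given all other coordinates, relative to $\rho_*$, is at most $Ce^{-c\epsilon^{-s}}$. This is at most $1/2$ for a small fixed $\epsilon$. The same bound then holds given only $x_1,\dots,x_{l-1}$. By the chain rule, with $\Theta$ as in Section 3,
$$H(\mu_N|\rho_*^{\otimes N})\ge\Theta(\tfrac12)\sum_l\mathbb E_{\mu_N}\rho_*(A_l).$$

The two-particle marginal of $\mu_N$ has bounded density. So inclusion–exclusion gives
$$\mathbb E|A_l|\ge c(l-1)r^d-C(l-1)^2r^{2d}.$$
Since $Nr^d\to0$, the sum is at least $cN^2r^d$, which is of order $N^{2-d/s}$. ∎
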